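\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sca}{\mathcal{S}}
\newcommand{\bd}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[P\'olya's inequalities on surfaces]{P\'olya's inequalities and total curvature on simply connected surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet and Neumann eigenvalues of a Riemannian disc of area $A$ and total absolute curvature $\omega$ satisfy P\'olya's inequalities $\mu_{k+1}A\leq 4\pi k\leq\lambda_{k}A$, for $k\geq\omega$, up to a relative error $C(\omega/k)^{\theta}$. Here $\theta$ is any exponent in $(0,1/4)$, and $C$ depends only on $\theta$ and on a lower bound for the isoperimetric constant. No pointwise curvature bound and no control of the boundary are needed. In particular, the result applies whenever the positive part of the total curvature stays away from $2\pi$ from below. Examples show that both the threshold $2\pi$ and the range $\omega=o(k)$ are optimal, for each boundary condition.
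\end{abstract}

\maketitle

\section{Introduction}

P\'olya conjectured that the Dirichlet eigenvalues $\lambda_{1}\leq\lambda_{2}\leq\ldots$ and the Neumann eigenvalues $0=\mu_{1}\leq\mu_{2}\leq\ldots$ of a plane domain of area $A$ lie on opposite sides of the value predicted by Weyl's law, that is,
\begin{equation}\label{polya}
\mu_{k+1}A\leq 4\pi k\leq\lambda_{k}A,\qquad k=1,2,\ldots.
\end{equation}
This is true for domains which tile the plane~\cite{poly,kell} and for the disc~\cite{flps}. For general domains, the results of Berezin, Li and Yau~\cite{bere,liya} and of Kr\"oger~\cite{krog} give~(\ref{polya}) up to a factor of two, and Speciel has recently obtained two thirds of the Dirichlet bound~\cite{spec}. The Neumann inequality for simply connected Lipschitz domains is announced in~\cite{neum}, a preprint which we know only by its title.

On surfaces there is no such lower bound. Freitas~\cite{frei} constructed metrics of positive curvature and area $\pi$ on the disc for which any prescribed number of Dirichlet eigenvalues is as small as we please. He used them to show that the hot spots conjecture and the nodal line conjecture both fail on simply connected surfaces. For these two conjectures the positive side has since been developed. The first was proved for simply connected plane domains in~\cite{open} and under nonpositive curvature in~\cite{djy}, and the second for simply connected plane domains in~\cite{noda}.

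These results concern only the second eigenvalue, whereas Freitas's theorem is about arbitrarily many. It leaves us with the question of what a metric must do in order to move the $k^{\rm th}$ eigenvalue a definite distance to the wrong side of $4\pi k/A$. Sharp answers in terms of the total curvature are classical for $k=1$, and may be found in Bandle's book~\cite{band}. For large $k$, the bounds which hold for all metrics, such as those of~\cite{kore,knpp}, necessarily miss the constant $4\pi$. Weyl's law has the right constant, but the index at which it sets in depends on the metric and on the boundary.

Our purpose here is to answer this question for simply connected surfaces. We show that there are exactly two ways of violating~(\ref{polya}) by a fixed factor. Either the isoperimetric constant degenerates, as it does in Freitas's family, or the total absolute curvature is at least of the order of $k$. Each mechanism does occur without the other, for both boundary conditions.

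\section{Main result}

Let $\sca$ be a simply connected surface with area $A$ and Gaussian curvature $K$. The class of surfaces we allow is defined in Section~\ref{abst} and contains all smooth compact Riemannian discs. Write
\[
\omega=\int_{\sca}|K|\,dA,\qquad \omega^{+}=\int_{\sca}\max(K,0)\,dA .
\]
The {\it isoperimetric constant} of $\sca$ is the infimum of ${\rm length}(\partial G)^{2}/{\rm area}(G)$ over all smooth Jordan domains $G$ whose closure lies in the interior of $\sca$.

\begin{theorem}\label{t1}
Given $\kappa>0$ and $0<\theta<1/4$, there exists $C=C(\kappa,\theta)$ such that every simply connected surface with isoperimetric constant at least $\kappa$ satisfies
\[
\lambda_{k}A\geq 4\pi k-C\omega^{\theta}k^{1-\theta}
\qquad\mbox{and}\qquad
\mu_{k+1}A\leq 4\pi k+C\omega^{\theta}k^{1-\theta}
\]
for all positive integers $k\geq\omega$.
\end{theorem}

Neither the length nor the curvature of the boundary enters these estimates, and $K$ may concentrate on arbitrarily small sets. The hypothesis is automatic in several natural situations.

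\begin{corollary}\label{c2}
The conclusion of Theorem~\ref{t1} holds in each of the following cases.
\begin{itemize}
\item[(i)] $\omega^{+}\leq 2\pi-\delta$ for some $\delta>0$, with $C=C(\delta,\theta)$. In particular, $C$ depends only on $\theta$ when $K\leq0$.
\item[(ii)] $\sca$ is a smooth Jordan domain in a closed surface $M$ which is not a topological sphere, with $C=C(M,\theta)$. Thus the inequalities~(\ref{polya}) hold up to $O(k^{1-\theta})$, uniformly over all such domains.
\end{itemize}
\end{corollary}

The next result shows that the number $2\pi$ in (i) cannot be reached, and that the condition $\omega/k\to0$, under which the relative error tends to zero, cannot be relaxed.

\begin{theorem}\label{t3}
Each of the inequalities
\[
\lambda_{k}A\leq(4\pi-c)k,\qquad \mu_{k+1}A\geq(4\pi+c)k
\]
holds, with a fixed $c>0$, along a sequence of simply connected surfaces and of indices $k\to\infty$. The surfaces may be chosen to satisfy either one of the following conditions:
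\begin{itemize}
\item[(a)] $K\geq0$ and $\omega=2\pi$;
\item[(b)] the isoperimetric constants are bounded away from zero and $\omega=O(k)$.
\end{itemize}
\end{theorem}

The proof of Theorem~\ref{t1} starts from the flat case, which we need for immersed discs and prove in Section~\ref{flat}. The ingredients used there are classical: the ladder of Landau levels, the identity behind H\"ormander's $\bar\partial$ estimate~\cite{horm}, and a count of zero modes by flux as in~\cite{ahca}, under a boundary condition of Atiyah--Patodi--Singer type~\cite{aps}. A first order factorization was also used by Rohleder~\cite{rohl} to compare the two spectra on simply connected domains.

The passage to curved metrics, which is the point of this paper, is made in Section~\ref{prt1}. We show that a surface can be cut in two along a hyperbolic geodesic so that the curvature is shared between the halves, while the number of eigenvalues lost is of lower order, whatever the boundary may be. Repeating this leaves pieces which are almost flat. The use of a centrepoint followed by a random cut is borrowed from the theory of geometric separators~\cite{mttv}.

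We do not know the best exponent $\theta$, and we have not been able to decide whether the error term may be dropped altogether when $K\leq0$. Multiply connected surfaces are not considered.

\section{Abstract surfaces\label{abst}}

As in~\cite{band,frei}, we work in isothermal coordinates on the unit disc $D$.

\begin{definition}
A smooth positive function $p$ on $D$ is {\it admissible} if $p\in L^{q}(D)$ for some $q>1$ and $\Delta\log p\in L^{1}(D)$. By a simply connected surface we mean $\sca=(D,p|dz|^{2})$ with $p$ admissible.
\end{definition}

We then have $A=\int_{D}p$ and $\omega=\frac12\int_{D}|\Delta\log p|$. The numbers $\lambda_{k}$ and $\mu_{k}$ are the min--max values of $\int_{D}|\nabla u|^{2}/\int_{D}p|u|^{2}$ on $H^{1}_{0}(D)$ and $H^{1}(D)$, respectively. By the Sobolev embedding both spectra are discrete, and each eigenvalue is continuous under convergence of $p$ in $L^{q}$.

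It is convenient to absorb the spectral parameter into the density. For admissible $V$, let $N_{D}(V)$ and $N_{N}(V)$ be the numbers of Dirichlet and Neumann eigenvalues smaller than $1$. These are the largest dimensions of subspaces of $H^{1}_{0}$ and of $H^{1}$ on which
\[
\int_{D}|\nabla u|^{2}-\int_{D}V|u|^{2}
\]
is negative definite. We also put $W(V)=\frac{1}{4\pi}\int_{D}V$. Multiplying $V$ by a constant changes neither $\omega$ nor the isoperimetric constant. We shall use the following three observations.

First, the densities $\rho^{2}V(\rho z)$ are smooth up to the boundary, have total absolute curvature at most that of $V$, and tend to $V$ in $L^{q}$ as $\rho\uparrow1$. The statement that $N_{D}(tV)\leq cW(tV)$ for all $t>0$ means that $\lambda_{k}A\geq4\pi k/c$ for all $k$. Likewise, $N_{N}(tV)\geq cW(tV)$ for all $t$ means that $\mu_{k+1}A\leq4\pi k/c$ for all $k$. Both statements therefore pass to the limit.

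Second, all of the above quantities are conformally invariant. Let $D_{+}$ be the upper half of $D$ and let $\chi:D_{+}\to D$ be conformal. Then $|\chi'(z)|\geq c|1-z^{2}|$, and the density $\widetilde V$ obtained by transplanting $V|_{D_{+}}$ satisfies
\[
\int_{D}\widetilde V^{q'}=\int_{D_{+}}V^{q'}|\chi'|^{2-2q'}<\infty
\]
for $q'>1$ close to $1$, by H\"older's inequality. Hence the restriction of a surface to a half--disc is again a surface in our sense. Its isoperimetric constant is at least that of the whole.

Third, suppose that the isoperimetric constant is at least $\kappa$, and let $A(\rho)$ and $\ell(\rho)$ be the area and perimeter of $\{|z|<\rho\}$. Schwarz's inequality gives $\kappa A(\rho)\leq\ell(\rho)^{2}\leq2\pi\rho A'(\rho)$, so that
\begin{equation}\label{decay}
\int_{|z|<\rho}V\leq\rho^{\kappa/2\pi}\int_{D}V,\qquad 0<\rho<1.
\end{equation}
This is the only way in which the isoperimetric hypothesis is used.

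Finally, we recall three classical results.
\begin{itemize}
\item[(T)] A block Toeplitz operator on the Hardy space of the circle with smooth invertible symbol is Fredholm, both in $L^{2}$ and in $H^{1/2}$. Its index is minus the winding number of the determinant of the symbol~\cite{bosi}.
\item[(BS)] If $B$ is a disc and $0\leq U\in L^{2}(B)$, then $\int_{B}Uu^{2}\leq\int_{B}|\nabla u|^{2}$ on a subspace of $H^{1}(B)$ of codimension at most $C_{B}(1+\|U\|_{L^{2}(B)})$~\cite{biso}.
\item[(C)] For every finite measure in the plane there is a point such that each closed half--plane containing it carries at least one third of the mass~\cite{rado}.
\end{itemize}

\section{Flat surfaces\label{flat}}

\begin{prop}\label{pflat}
If $V$ is admissible and $\log V$ is harmonic, then
\[
N_{D}(V)\leq W(V)\leq N_{N}(V).
\]
\end{prop}

By the first observation of Section~\ref{abst}, we may assume that $V=|F'|^{2}$, where $F$ is holomorphic and $F'\neq0$ on a neighbourhood of $\overline D$. In this section we use the local coordinate $\zeta=F(z)$. Functions are complex valued, and norms and scalar products are those of $L^{2}(dA)$. The outer unit normal is regarded as a complex number $\nu$, and $\tau=i\nu$ is the unit tangent.

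Given a real number $\beta$ and a constant $m\times m$ matrix $T$, consider the unitary connection on $\CM^{m}$--valued functions defined by
\[
\nabla^{\mathcal A}=d+\mathcal A,\qquad
\mathcal A=\tfrac12\left[(\beta\zeta+T^{*})\,d\bar\zeta-(\beta\bar\zeta+T)\,d\zeta\right],
\]
together with the operators
\[
\partial_{+}=2\partial_{\zeta}-\beta\bar\zeta,\quad
\partial_{-}=2\partial_{\bar\zeta}+\beta\zeta,\quad
L=\partial_{+}-T,\quad
\bar L=\partial_{-}+T^{*}.
\]
The formal adjoint of $L$ is $-\bar L$, and
\[
R:=[L,\bar L]=4\beta+T^{*}T-TT^{*}.
\]
Since $\nu L-\bar\nu\bar L=-2i\nabla^{\mathcal A}_{\tau}$, integration by parts gives
\begin{equation}\label{boch}
\|Lw\|^{2}=\|\bar Lw\|^{2}+(Rw,w)+\bd(w),\qquad
\bd(w)=2\oint\langle-i\nabla^{\mathcal A}_{\tau}w,w\rangle\,ds .
\end{equation}
By continuity this holds for all $w\in H^{1}(D;\CM^{m})$.

\begin{lem}\label{index}
Let $Z$ be a smooth Hermitian matrix function on $\partial D$ with zero trace. There is a closed subspace $X$ of $H^{1}(D;\CM^{m})$ on which $\bd(w)+\oint\langle Zw,w\rangle\,ds\geq0$, and such that $L:X\to L^{2}$ is Fredholm with index larger than $-4m\beta W(V)$.
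\end{lem}

\begin{proof}
In terms of the parameter $z=e^{it}$, the boundary form in question is $2\int_{0}^{2\pi}\langle(-i\partial_{t}+a)w,w\rangle\,dt$, where $a$ is Hermitian. Since $\oint\bar\zeta\,d\zeta=2iA$,
\[
\int_{0}^{2\pi}\tr a\,dt=-i\oint\tr\mathcal A=-2m\beta A .
\]
Solve $Y'=-iaY$ with $Y(0)=I$, and write $Y(2\pi)=e^{-2\pi i\Theta}$ with $0\leq\Theta<I$. Then $G=Ye^{it\Theta}$ is a smooth unitary loop, and
\[
G^{-1}(-i\partial_{t}+a)G=-i\partial_{t}+\Theta .
\]
The winding number of $\det G$ is $\tr\Theta+4m\beta W$.

Let $P_{-}$ be the projection onto the strictly negative Fourier modes. Put $bw=P_{-}(G^{-1}w|_{\partial D})$ and $X=\ker b$. The boundary form is nonnegative on $X$.

The operator $L$ differs from $(2/F')\partial_{z}$ by a compact operator. The maps $\partial_{z}:H^{1}\to L^{2}$ and $b:H^{1}\to P_{-}H^{1/2}$ are both onto. Hence $\partial_{z}|_{\ker b}$ and $b|_{\ker\partial_{z}}$ have the same kernel and isomorphic cokernels. Now $\ker\partial_{z}$ consists of the antiholomorphic functions, whose traces form the space $\CM^{m}\oplus P_{-}H^{1/2}$. On the second summand $b$ acts as $P_{-}G^{-1}$. By (T), applied after the change $t\mapsto-t$, the index of this operator is minus the winding number of $\det G$. The index of $L|_{X}$ is thus $m-\tr\Theta-4m\beta W$, and $\tr\Theta<m$.
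\end{proof}

\begin{proof}[Proof of Proposition~\ref{pflat}]
Fix $n\geq2$, let $t_{j}=\sqrt{1-j/n}$, and define the shift $S$ on $\CM^{n}$ by $Se_{j}=t_{j}e_{j+1}$ for $j<n$ and $Se_{n}=0$. If $\Pi_{1}$ is the projection onto $e_{1}$, then
\begin{equation}\label{shift}
n^{-1}+S^{*}S-SS^{*}=\Pi_{1}.
\end{equation}

{\it Dirichlet conditions.} Take $m=n$, $\beta=1/(4n)$, $T=S$ and $Z=0$. By~(\ref{boch}) and~(\ref{shift}),
\[
\|Lw\|^{2}\geq\|\bar Lw\|^{2}+\|w_{1}\|^{2},\qquad w\in X.
\]
If $Lw=0$, then $w_{1}=0$ and $\partial_{-}w_{j}+t_{j}w_{j+1}=0$ for $j<n$, so that $w=0$. The range of $L|_{X}$ therefore has codimension smaller than $W$.

Let $k\geq W$. The span of the first $k$ Dirichlet eigenfunctions then contains some $u\neq0$ with $ue_{1}=Lw$ and $w\in X$. We have $\partial_{+}w_{1}=u$ and $\|w_{1}\|\leq\|u\|$. Since $u$ vanishes on the boundary, $\|2\partial_{\bar\zeta}u\|=\|\nabla u\|$ and
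\[
\|u\|^{2}=-(w_{1},\partial_{-}u)\leq\|u\|\,\|\partial_{-}u\|\leq\big(\sqrt{\lambda_{k}}+\beta\max|F|\big)\|u\|^{2}.
\]
Letting $n\to\infty$ gives $\lambda_{k}\geq1$. Thus $N_{D}\leq W$.

{\it Neumann conditions.} Take $\beta=-1/(4n)$ and $m=n+1$, with basis $e_{0},\ldots,e_{n}$. Let $Te_{0}=0$, $Te_{1}=e_{0}/\sqrt2$, and $Te_{j}=S^{*}e_{j}$ for $j\geq2$. Writing $w=(u/\sqrt2,v)$, the equation $Lw=0$ becomes
\[
\partial_{+}u=v_{1},\qquad(\partial_{+}-S^{*})v=0 .
\]
In particular, $u$ determines $w$.

Apply~(\ref{boch}) to $v$ with the matrix $S^{*}$, for which $R=-\Pi_{1}$, and denote the corresponding boundary form by $\bd'$. The first component of $(\partial_{-}+S)v$ is $\partial_{-}v_{1}$, so
\[
0\geq\|\partial_{-}v_{1}\|^{2}-\|v_{1}\|^{2}+\bd'(v).
\]
We also have
\[
\|\partial_{-}v_{1}\|^{2}\geq-2\re(\partial_{-}v_{1},u)-\|u\|^{2}
=2\|v_{1}\|^{2}-2\re\oint\nu v_{1}\bar u\,ds-\|u\|^{2}.
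\]
Finally, the scalar case $T=0$ of~(\ref{boch}), with boundary form $\bd_{0}$, gives
\[
\|v_{1}\|^{2}=\|\partial_{+}u\|^{2}
=\tfrac12\left(\|\partial_{+}u\|^{2}+\|\partial_{-}u\|^{2}\right)+2\beta\|u\|^{2}+\tfrac12\bd_{0}(u).
\]
Combining the last three displays, we obtain
\[
\tfrac12\left(\|\partial_{+}u\|^{2}+\|\partial_{-}u\|^{2}\right)
+\Big[\tfrac12\bd_{0}(u)+\bd'(v)-2\re\oint\nu v_{1}\bar u\,ds\Big]\leq(1-2\beta)\|u\|^{2}.
\]
The bracket equals $\bd(w)+\oint\langle Zw,w\rangle\,ds$ for a Hermitian $Z$ whose only nonzero entries are in positions $(0,1)$ and $(1,0)$. By Lemma~\ref{index} it is nonnegative on a subspace of $\ker L$ of dimension larger than $W$. For the corresponding functions $u$,
\[
\|\nabla u\|\leq\big(\sqrt{1-2\beta}+|\beta|\max|F|\big)\|u\|.
\]
Letting $n\to\infty$, we see that $\mu_{k+1}\leq1$ whenever $k\leq W$. By scaling, $\mu_{k+1}A\leq4\pi k$ for all $k$, which gives $N_{N}\geq W$.
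\end{proof}

\section{Proof of Theorem~\ref{t1}\label{prt1}}

From now on functions are real valued, and integrals are taken with respect to Lebesgue measure unless another measure is shown.

\subsection*{Almost flat surfaces}
Small total curvature does not make a density uniformly close to a flat one, since the curvature may concentrate. The first lemma shows that the resulting peaks affect only a small proportion of the eigenvalues.

\begin{lem}\label{almost}
There are absolute constants $C,\eta_{1}>0$ and, for each $r\geq1$, a constant $c_{r}>0$ with the following property. If $0<\eta\leq\eta_{1}$ and $V$ is admissible with $\omega\leq c_{r}\eta^{1+1/r}$, then
\[
N_{D}(V)\leq(1+C\eta)W(V),\qquad N_{N}(V)\geq(1-C\eta)W(V).
\]
\end{lem}

\begin{proof}
We may assume that $V$ is smooth and positive on $\overline D$. Put $\eps=c_{r}\eta^{1+1/r}$. Let $\log V_{0}$ be the harmonic function with the same boundary values as $\log V$, and let $P$ be the Green potential of the measure $dm=\frac12|\Delta\log V|\,dx\,dy$, whose mass is at most $\eps$. Then $|\log(V/V_{0})|\leq2P$. With $g=e^{2P}-1$ we thus have
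\begin{equation}\label{split}
|V-V_{0}|\leq gV_{0}\leq\eta V_{0}+U,\qquad U=(g-\eta)_{+}V_{0}.
\end{equation}
The Green function of $D$ is at most $\frac1{2\pi}\log(2/|z-z'|)$, so Jensen's inequality gives
\[
g(z)\leq\frac1\eps\int_{D}\left[\left(\frac{2}{|z-z'|}\right)^{\eps/\pi}-1\right]dm(z').
\]
By Minkowski's inequality, $\|g\|_{L^{2r}(D)}\leq C_{r}\eps$ as soon as $2r\eps\leq\pi$. Note that $(g-\eta)_{+}\leq\eta^{1-r}g^{r}$. Given an absolute constant $\sigma\in(0,1)$, to be fixed below, we may therefore choose $c_{r}$ so that
\begin{equation}\label{gsmall}
\|g\|_{L^{2}(D)}\leq\eta,\qquad\|(g-\eta)_{+}\|_{L^{2}(D)}\leq\sigma\eta^{2}.
\end{equation}
The construction is conformally invariant, so~(\ref{gsmall}) remains true after any automorphism of $D$.

Let $B_{j}=\{|z|<j/4\}$ for $j=1,2,3$. Choose automorphisms $\phi_{i}$ of $D$ such that the sets $\phi_{i}(B_{1})$ cover $D$, while no point lies in more than $n_{0}$ of the sets $\phi_{i}(B_{3})$. Here $n_{0}$ is absolute. We work in the coordinate given by $\phi_{i}$, transforming $V_{0}$ and $U$ as densities, and put $M_{i}=\sup_{B_{2}}V_{0}$. Since $V_{0}$ is subharmonic in this coordinate,
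\[
\sup_{B_{1}}V_{0}\leq C\int_{B_{2}}V_{0},\qquad M_{i}\leq C\int_{B_{3}}V_{0}.
\]
In particular $\sum_{i}M_{i}\leq CW(V_{0})$. Together with~(\ref{split}) and~(\ref{gsmall}), this gives
\begin{equation}\label{areas}
|W(V)-W(V_{0})|\leq C\eta W(V_{0}).
\end{equation}

We claim that
\begin{equation}\label{local}
\int_{B_{1}}Uu^{2}\leq\frac{\eta}{n_{0}}\int_{B_{2}}\left(|\nabla u|^{2}+V_{0}u^{2}\right)
\end{equation}
on a subspace of $H^{1}(D)$ of codimension at most $C\eta M_{i}$. If $\eta M_{i}\geq1$, this follows from (BS) applied to $n_{0}U/\eta$, whose norm in $L^{2}(B_{1})$ is at most $n_{0}\eta M_{i}$.

If $\eta M_{i}<1$, no condition on $u$ is needed. To see this, let $\bar u$ be the Lebesgue mean of $u$ over $B_{2}$. Poincar\'e's inequality gives
\[
\bar u^{2}\sup_{B_{1}}V_{0}\leq C\int_{B_{2}}V_{0}\bar u^{2}\leq C\int_{B_{2}}\left(V_{0}u^{2}+M_{i}|\nabla u|^{2}\right).
\]
Hence, by~(\ref{gsmall}) and the Sobolev inequality,
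\[
\int_{B_{1}}Uu^{2}\leq\sigma\eta^{2}\|u\|_{L^{4}(B_{1})}^{2}\sup_{B_{1}}V_{0}
\leq C\sigma\eta^{2}\int_{B_{2}}\left(V_{0}u^{2}+M_{i}|\nabla u|^{2}\right).
\]
This implies~(\ref{local}) once $\sigma$ is small enough, and the claim is proved.

Summing over $i$ and using~(\ref{split}), we find a subspace of $H^{1}(D)$ of codimension at most $C\eta W(V_{0})$ on which
\[
\int_{D}|V-V_{0}|u^{2}\leq\eta\int_{D}|\nabla u|^{2}+2\eta\int_{D}V_{0}u^{2}.
\]
It follows that
\begin{align*}
N_{D}(V)&\leq N_{D}\Big(\frac{1+2\eta}{1-\eta}V_{0}\Big)+C\eta W(V_{0}),\\
N_{N}(V)&\geq N_{N}\Big(\frac{1-2\eta}{1+\eta}V_{0}\Big)-C\eta W(V_{0}).
\end{align*}
Proposition~\ref{pflat} and~(\ref{areas}) complete the proof.
\end{proof}

\subsection*{Cutting a surface in two}
Dirichlet--Neumann bracketing gives inequalities in the directions opposite to those we need. The next lemma reverses them at a small cost, provided that the cut is well chosen. Note that the curvature does not appear in it.

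\begin{lem}\label{cut}
Let $V$ be admissible with isoperimetric constant at least $\kappa$, and let $\gamma>1/2$ and $0<\eta\leq1$. There is a diameter of $D$ such that the restrictions $V_{\pm}$ of $V$ to the two half--discs $D_{\pm}$ satisfy
\begin{align*}
N_{D}(V)&\leq N_{D}\big((1+\eta)V_{+}\big)+N_{D}\big((1+\eta)V_{-}\big)+E,\\
N_{N}\big((1+\eta)V\big)&\geq N_{N}(V_{+})+N_{N}(V_{-})-E,
\end{align*}
where $E=C(\kappa,\gamma)\left[1+(W(V)/\eta)^{\gamma}\right]$.
\end{lem}

\begin{proof}
Let $dm=(1+1/\eta)V\,dx\,dy$, and let $M\leq8\pi W(V)/\eta$ be its mass. For a given diameter, let $\Pi_{\pm}\supset D_{\pm}$ be the two half--planes which it determines. Let $\mathcal H_{\pm}$ be the space of harmonic functions on $\Pi_{\pm}$ with finite Dirichlet integral. We first show that the diameter can be chosen so that
\begin{equation}\label{harm}
\int_{D_{\pm}}h^{2}\,dm\leq\frac12\int_{\Pi_{\pm}}|\nabla h|^{2}
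\end{equation}
on subspaces of $\mathcal H_{\pm}$ of codimension at most $C(\kappa,\gamma)(1+M)^{\gamma}$.

Rotate so that the half--plane under consideration is $\Pi=\{y>0\}$, and write $z=x+iy=\rho e^{i\vartheta}$. Each $h$ is the real part of a unique holomorphic $f$ with $\im f(i)=0$, and $\int_{\Pi}|f'|^{2}=\int_{\Pi}|\nabla h|^{2}$. Given integers $n\geq2$ and $J\geq1$, let
\[
b(z)=\prod_{j=0}^{J}\left(\frac{z-i2^{-j}}{z+i2^{-j}}\right)^{n}.
\]
Let $\mathcal H'$ consist of those $h$ for which $f/b$ is holomorphic in $\Pi$. This subspace has codimension at most $2n(J+1)$, and it is a Hilbert space for the Dirichlet integral.

In the variable $w=(z-i)/(z+i)$, write $f=\sum_{l\geq1}a_{l}w^{l}$ and $f/b=\sum_{l\geq0}c_{l}w^{l}$. Dividing out a Blaschke product preserves the Hardy norm and does not increase the Dirichlet integral~\cite{carl}. Hence
\[
\sum(1+l)|c_{l}|^{2}\leq\sum(1+l)|a_{l}|^{2}\leq\frac2\pi\int_{\Pi}|\nabla h|^{2}.
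\]
For $|z|<1$ we have $1-|w|^{2}=4y/|z+i|^{2}\geq y$, and therefore $\sum|w|^{2l}/(1+l)\leq\log(e/y)$. Schwarz's inequality now yields
\[
h(z)^{2}\leq|b(z)|^{2}\log\frac ey\int_{\Pi}|\nabla h|^{2},\qquad h\in\mathcal H',\quad z\in D\cap\Pi .
\]
This bounds the reproducing kernel of $\mathcal H'$ on the diagonal. The quadratic form $\int h^{2}dm$ on $\mathcal H'$ thus has trace at most
\[
I=\int_{D\cap\Pi}|b|^{2}\log\frac ey\,dm,
\]
and at most $2I$ of its eigenvalues exceed $1/2$. So~(\ref{harm}) holds on a subspace of codimension at most $2n(J+1)+2I$.

If $2^{-j-1}\leq\rho\leq2^{-j}$ with $0\leq j\leq J$, then
\[
\left|\frac{z-i2^{-j}}{z+i2^{-j}}\right|^{2}=1-\frac{2^{2-j}y}{|z+i2^{-j}|^{2}}\leq1-\frac{\sin\vartheta}{2}.
\]
Consequently $|b|^{2}\leq e^{-(n/2)\sin\vartheta}$ for $2^{-J}\leq\rho<1$, while $|b|\leq1$ throughout $\Pi$. Averaging over the direction of the diameter makes $\vartheta$ uniformly distributed at each point of $D$. The mean of the sum $I_{+}+I_{-}$ of the two integrals is therefore at most
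\[
\frac Cn\int_{D}\Big(\log n+\log\frac e\rho\Big)dm+C\int_{\rho<2^{-J}}\log\frac e\rho\,dm
\leq C(\kappa)M\left(\frac{\log n}{n}+2^{-\kappa J/4\pi}\right),
\]
where we used~(\ref{decay}). Take $n=\lceil\sqrt M\rceil+1$ and $J=\lceil(4\pi/\kappa)\log_{2}(2+M)\rceil$. For some diameter both codimensions are then at most $C(\kappa)(1+\sqrt M)\log(2+M)$. This proves the assertion about~(\ref{harm}).

Suppose now that $u=u_{0}+h$ on one of the half--discs, where $u_{0}$ and $h$ are orthogonal for the Dirichlet integral. Suppose also that the odd or even reflection of $h$ in the unit circle belongs to the subspace just found. Reflection doubles the Dirichlet integral, and $u^{2}\leq(1+\eta)u_{0}^{2}+(1+1/\eta)h^{2}$. Hence~(\ref{harm}) gives
\begin{equation}\label{compare}
\int_{D_{\pm}}\left(|\nabla u_{0}|^{2}-(1+\eta)Vu_{0}^{2}\right)\leq\int_{D_{\pm}}\left(|\nabla u|^{2}-Vu^{2}\right).
\end{equation}

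For $u\in H^{1}_{0}(D)$, let $u_{0}$ be the projection of $u|_{D_{\pm}}$ onto $H^{1}_{0}(D_{\pm})$. Then $h$ is harmonic and vanishes on the circular arc, so its odd reflection lies in $\mathcal H_{\pm}$. Take a subspace of dimension $N_{D}(V)$ on which the form associated with $V$ is negative. After imposing at most $E$ linear conditions,~(\ref{compare}) holds on both sides of the diameter. What remains is mapped injectively onto a subspace of $H^{1}_{0}(D_{+})\oplus H^{1}_{0}(D_{-})$ on which the form associated with $(1+\eta)V$ is negative. This is the first inequality of the lemma.

For $u\in H^{1}(D_{\pm})$, let $u_{0}$ be the projection of $u$ onto the functions which vanish on the diameter. Now $h$ is harmonic and satisfies the Neumann condition on the arc, so its even reflection lies in $\mathcal H_{\pm}$. The two functions $u_{0}$ fit together to form an element of $H^{1}(D)$. The same argument, starting from a negative subspace of $H^{1}(D_{+})\oplus H^{1}(D_{-})$, gives the second inequality.
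\end{proof}

The cut can also be made to divide the curvature. In the Klein model of the hyperbolic plane geodesics are straight chords, and we apply (C) in this model to the measure $|K|\,dA$, assumed to be nonzero. The resulting point lies in the open disc, since otherwise some half--plane containing it would carry no mass. Move it to the origin by an automorphism of $D$ before using Lemma~\ref{cut}. Then, whichever diameter the lemma selects,
\begin{equation}\label{third}
\omega(V_{\pm})\leq\tfrac23\,\omega(V).
\end{equation}

\subsection*{Iteration}
Since $1/\theta-1>3$, we may fix $r\geq1$ and $\gamma\in(1/2,2/3)$ such that
\begin{equation}\label{expo}
1+\frac1r+\frac{2\gamma}{1-\gamma}\leq\frac1\theta-1 .
\end{equation}
From here on, constants depend only on $\kappa$ and $\theta$. Let $V$ be admissible with isoperimetric constant at least $\kappa$, and write $W=W(V)$. We shall prove that, for $0<\eta\leq\min(\eta_{1},1)$,
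\begin{equation}\label{count}
\begin{aligned}
N_{D}(V)&\leq(1+C\eta)W+C\omega\eta^{1-1/\theta},\\
N_{N}(V)&\geq(1-C\eta)W-C\omega\eta^{1-1/\theta}.
\end{aligned}
\end{equation}

Put $\eps=c_{r}\eta^{1+1/r}$. For each boundary condition we construct a binary tree of simply connected pieces of $D$, each carrying a constant multiple of $V$. The root is $D$ with the density $V$. For a piece $v$, let $\omega_{v}$ be its total absolute curvature and let $W_{v}=\frac1{4\pi}\int_{v}V$. If $\omega_{v}\leq\eps$, the piece is a leaf. Otherwise we map it conformally onto $D$ so that~(\ref{third}) applies, and cut it by Lemma~\ref{cut} with the parameter
\[
\eta_{v}=\eta\,(\eps/\omega_{v})^{1/2}.
\]
In the Dirichlet case the two halves receive the density of $v$ multiplied by $1+\eta_{v}$. In the Neumann case we apply the lemma to the density of $v$ divided by $1+\eta_{v}$, and the halves receive this smaller density.

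By~(\ref{third}) the tree is finite, and along any branch
\[
\sum\eta_{v}\leq\eta\sum_{j\geq0}(2/3)^{j/2}\leq6\eta .
\]
All densities therefore lie between $e^{-6\eta}V$ and $e^{6\eta}V$. The leaves partition $D$ up to a null set, and Lemma~\ref{almost} applies to each of them. We obtain
\[
N_{D}(V)\leq(1+C\eta)W+C\Sigma,\qquad N_{N}(V)\geq(1-C\eta)W-C\Sigma,
\]
where $\Sigma$ is the sum of $1+(W_{v}/\eta_{v})^{\gamma}$ over the pieces which were cut in the corresponding tree.

To estimate $\Sigma$, group these pieces according to the condition $t\eps<\omega_{v}\leq\frac32t\eps$, where $t=(3/2)^{j}$ and $j=0,1,\ldots$. By~(\ref{third}), no piece lies in the same group as one of its descendants. The pieces of a group are thus disjoint. Their number is at most $\omega/(t\eps)$, and their values $W_{v}$ add up to at most $W$. By H\"older's inequality the group contributes at most
\[
\frac{\omega}{t\eps}+C\left(\frac{\omega}{t\eps}\right)^{1-\gamma}\left(\frac{t^{1/2}W}{\eta}\right)^{\gamma}.
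\]
As $\gamma<2/3$, these bounds may be summed over $j$. This gives
\[
\Sigma\leq C\frac\omega\eps+C(\eta W)^{\gamma}\left(\frac{\omega}{\eps}\,\eta^{-2\gamma/(1-\gamma)}\right)^{1-\gamma}
\leq C\eta W+C\omega\eta^{1-1/\theta},
\]
by Young's inequality and~(\ref{expo}). We have proved~(\ref{count}).

Now let $\sca=(D,p|dz|^{2})$ be as in Theorem~\ref{t1}. If $\omega=0$, the result is Proposition~\ref{pflat}. Otherwise, fix $\eta_{0}\leq\min(\eta_{1},1)$ so that $C\eta_{0}\leq1/2$ for the constant in~(\ref{count}). For $k\geq\omega$ take $\eta=\eta_{0}(\omega/k)^{\theta}$, so that
\[
\omega\eta^{1-1/\theta}=\eta_{0}^{-1/\theta}\eta k .
\]
For $\lambda>\lambda_{k}$ we have $N_{D}(\lambda p)\geq k$, while $N_{N}(\mu_{k+1}p)\leq k$. Letting $\lambda\downarrow\lambda_{k}$, we deduce from~(\ref{count}) that
\[
k\leq(1+C\eta)\frac{\lambda_{k}A}{4\pi}+C'\eta k,\qquad
k\geq(1-C\eta)\frac{\mu_{k+1}A}{4\pi}-C'\eta k .
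\]
Since $\eta k=\eta_{0}\omega^{\theta}k^{1-\theta}$, the theorem follows. \qed

\section{Proofs of Corollary~\ref{c2} and Theorem~\ref{t3}}

\begin{proof}[Proof of Corollary~\ref{c2}]
By the isoperimetric inequality of Alexandrov and Huber~\cite{band,hube}, every smooth Jordan domain $G$ in $\sca$ satisfies
\[
{\rm length}(\partial G)^{2}\geq2(2\pi-\omega^{+})\,{\rm area}(G).
\]
In case (i) we may therefore take $\kappa=2\delta$.

In case (ii), any Jordan curve in $M$ shorter than some $\ell_{0}(M)$ lies in one of finitely many coordinate discs, where it bounds a domain of area at most $C(M)$ times its length squared. As $M$ is not a sphere, this is the only disc in $M$ bounded by that curve. For longer curves the isoperimetric quotient is at least $\ell_{0}^{2}/{\rm area}(M)$. The last assertion follows because $\omega\leq\int_{M}|K|\,dA$. The finitely many indices below this bound are covered by the monotonicity of $\mu_{k+1}$ in $k$ and the positivity of $\lambda_{k}$.
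\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
(a) We use the same degeneration into a long tube as in~\cite{frei}. Close one end of a flat cylinder of radius $1$ and length $\ell$ with a fixed smooth convex cap. The resulting disc has $K\geq0$, $\omega=2\pi$ and $A=2\pi\ell+O(1)$.

Test functions supported in the cylinder and depending only on the axial variable show that $\lambda_{k}\leq(\pi k/\ell)^{2}$. Taking $\ell=k^{2}$, we get $\lambda_{k}A/k\to0$.

For the Neumann problem, let $k$ be the number of eigenvalues smaller than $1$. On the cylinder, all modes which depend on the angle have eigenvalue at least $1$. Bracketing along the rim of the cap therefore gives $k=\ell/\pi+O(1)$. Since $\mu_{k+1}\geq1$,
\[
\liminf_{\ell\to\infty}\frac{\mu_{k+1}A}{k}\geq2\pi^{2}>4\pi .
\]

(b) By (a) there is a smooth disc with $\lambda_{k_{0}}A<4\pi k_{0}$ for some $k_{0}$, and there is one with $\mu_{k_{0}+1}A>4\pi k_{0}$ for some $k_{0}$. Transplant either of them conformally to the unit square $Q$. The resulting density is bounded. Approximate it in $L^{2}$ by a smooth positive density $p$ which equals $1$ near $\partial Q$, so closely that the strict inequality persists.

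Extend $p$ periodically to the square of side $n$. By the Schwarz--Christoffel formula, this defines a surface in the sense of Section~\ref{abst}. Its area and its total absolute curvature are $n^{2}$ times those of $(Q,p)$, and its isoperimetric constant is at least $4\pi\min p/\max p$. For $k=n^{2}k_{0}$, bracketing along the sides of the unit squares gives
\[
\lambda_{k}\leq\lambda_{k_{0}}(Q,p),\qquad\mu_{k+1}\geq\mu_{k_{0}+1}(Q,p).
\]
Letting $n\to\infty$ produces the required sequences.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ahca} Y. Aharonov and A. Casher, Ground state of a spin-$1/2$ charged particle in a two-dimensional magnetic field, Phys. Rev. A {\bf 19} (1979), 2461--2462.

\bibitem{aps} M. F. Atiyah, V. K. Patodi and I. M. Singer, Spectral asymmetry and Riemannian geometry I, Math. Proc. Cambridge Philos. Soc. {\bf 77} (1975), 43--69.

\bibitem{band} C. Bandle, {\it Isoperimetric inequalities and applications}, Pitman, 1980.

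\bibitem{bere} F. A. Berezin, Covariant and contravariant symbols of operators, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 36} (1972), 1134--1167.

\bibitem{biso} M. Sh. Birman and M. Z. Solomyak, {\it Quantitative analysis in Sobolev imbedding theorems and applications to spectral theory}, Amer. Math. Soc. Transl. (2) {\bf 114}, 1980.

\bibitem{bosi} A. B\"ottcher and B. Silbermann, {\it Analysis of Toeplitz operators}, 2nd ed., Springer, 2006.

\bibitem{carl} L. Carleson, A representation formula for the Dirichlet integral, Math. Z. {\bf 73} (1960), 190--196.

\bibitem{djy} H. Deng, X. Jiang and X. Yang, Strict hot spots of second Neumann eigenfunctions on simply connected Lipschitz domains in Riemannian surfaces of nonpositive curvature, arXiv:2612.20931.

\bibitem{flps} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, P\'olya's conjecture for Euclidean balls, Invent. Math. {\bf 234} (2023), 129--169.

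\bibitem{frei} P. Freitas, Closed nodal lines and interior hot spots of the second eigenfunction of the Laplacian on surfaces, Indiana Univ. Math. J. {\bf 51} (2002), 305--316.

\bibitem{horm} L. H\"ormander, $L^{2}$ estimates and existence theorems for the $\bar\partial$ operator, Acta Math. {\bf 113} (1965), 89--152.

\bibitem{hube} A. Huber, On the isoperimetric inequality on surfaces of variable Gaussian curvature, Ann. of Math. {\bf 60} (1954), 237--247.

\bibitem{knpp} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich, An isoperimetric inequality for Laplace eigenvalues on the sphere, J. Differential Geom. {\bf 118} (2021), 313--333.

\bibitem{kell} R. Kellner, On a theorem of P\'olya, Amer. Math. Monthly {\bf 73} (1966), 856--858.

\bibitem{kore} N. Korevaar, Upper bounds for eigenvalues of conformal metrics, J. Differential Geom. {\bf 37} (1993), 73--93.

\bibitem{krog} P. Kr\"oger, Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space, J. Funct. Anal. {\bf 106} (1992), 353--357.

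\bibitem{liya} P. Li and S.-T. Yau, On the Schr\"odinger equation and the eigenvalue problem, Comm. Math. Phys. {\bf 88} (1983), 309--318.

\bibitem{mttv} G. L. Miller, S.-H. Teng, W. Thurston and S. A. Vavasis, Separators for sphere-packings and nearest neighbor graphs, J. ACM {\bf 44} (1997), 1--29.

\bibitem{open} OpenAI, Strict hot spots and absence of interior critical points on smooth simply connected planar domains, preprint, 2026, github.com/openai/math.

\bibitem{poly} G. P\'olya, On the eigenvalues of vibrating membranes, Proc. London Math. Soc. (3) {\bf 11} (1961), 419--433.

\bibitem{rado} R. Rado, A theorem on general measure, J. London Math. Soc. {\bf 21} (1946), 291--300.

\bibitem{rohl} J. Rohleder, Inequalities between Neumann and Dirichlet Laplacian eigenvalues on planar domains, Math. Ann. (2025).

\bibitem{spec} R. Speciel, Planar Dirichlet eigenvalue bounds from a trace identity, arXiv:2610.05636.

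\bibitem{noda} {\it Multiplicity of the second Dirichlet eigenvalue and the nodal line conjecture on simply connected plane domains}, preprint, arXiv:2612.11171.

\bibitem{neum} {\it Strict Neumann P\'olya inequality for simply connected planar Lipschitz domains}, preprint, arXiv:2612.14211.

\end{thebibliography}

\end{document}
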